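\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\sV}{{\mathsf V}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
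\DeclareMathOperator{\res}{res}

\title[Monodromy of wild Galois covers]{Big monodromy for Galois covers of curves
in characteristic dividing the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study curves with an action of a finite group $G$ in characteristic $p$,
where $p$ may divide $|G|$ and the ramification is arbitrary.
When the genus of the quotient exceeds an explicit bound depending only on $G$ and $p$,
we determine the connected $\ell$-adic monodromy group on every irreducible component
of the moduli stack. It is as large as the action of $G$ allows.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, and let $\pi\colon Y\to C$ be a Galois cover with group $G$
of smooth projective connected curves. We denote by $g$ the genus of $C$.
When $Y$ moves in its moduli space, the monodromy on $H^1(Y)$ preserves the cup product
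and commutes with $G$. We say that the monodromy is \textit{big} if the identity component
of its Zariski closure is the derived group of the identity component of the centralizer
of $G$ in $\mathrm{Sp}(H^1(Y))$.

Over $\mathbb C$ these are the higher Prym representations of mapping class groups.
Putman--Wieland \cite{PW} conjectured that they have no nonzero finite orbits,
and related this to the abelianizations of finite index subgroups.
Looijenga \cite{Lo} computed the monodromy for abelian covers, and
Grunewald--Larsen--Lubotzky--Malestein \cite{GLLM} treated a class of covers which
extend over a handlebody.
Landesman--Litt \cite{LL1}, \cite{LL2} used isomonodromic deformations to prove the
Putman--Wieland conjecture when $g$ is large compared with $G$.
The result closest to ours is due to Landesman--Litt--Sawin \cite{LLS}.
Let $r$ be the largest dimension of an irreducible representation of $G$.
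They show that the monodromy is big if $\pi$ is \'etale and $g\ge 2r+2$,
and for arbitrary $\pi$ if $g>\max(2r+1,r^2)$.

In characteristic $p$ the monodromy group governs the distribution of the
Artin $L$-functions of the covers (see Katz--Sarnak \cite{KS}).
If $p\nmid |G|$, it can be read off from characteristic zero by tame specialization.
This breaks down when $p$ divides $|G|$.
A wildly ramified cover need not lift.
An \'etale cover does lift, but the space of such covers is in general not finite
over $\cM_g$, and specialization only gives an upper bound for the monodromy.
Katz \cite{Katz} computed many monodromy groups with wild ramification,
for families which arise by twisting a fixed sheaf with a large linear space of functions.
The moduli space of $G$-covers has no such description in general.

In this paper we solve the problem in large genus, for every $G$ and every $p$.
We take any irreducible component of the moduli stack of curves with a faithful
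$G$-action in characteristic $p$, with generic member $\pi\colon Y\to C$.
We prove that the $\ell$-adic monodromy is big (Theorem \ref{main})
as soon as one of the following conditions holds:
\begin{itemize}
\item[(A)] $g>3\dim V+\dim H^1(G,V)$ for every simple $\Fbar[G]$-module $V$;
\item[(B)] $g\ge 3$, and every intermediate cover $Y_1\to C$ of degree $d\ge2$
has discriminant of degree greater than $3d(d-1)$.
\end{itemize}
Condition (A) does not involve the ramification.
For a $p$-group with $d$ generators it holds when $g\ge d+4$, whatever the order of the group.
As a consequence, the Jacobian of $Y$ has endomorphism algebra $\QQ[G]$, the analogue of
the Putman--Wieland conjecture holds, and $Y$ dominates no curve of positive genus
defined over $\Fbar$ (Corollary \ref{cor}).
The last statement should be compared with the conjecture of Bogomolov--Tschinkel \cite{BT}
that a curve of genus at least two over $\Fbar$ has \'etale covers dominating all such curves.
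We do not settle the case of arbitrary \'etale covers in a fixed genus;
Remark \ref{limit} shows where our method stops.

Three ideas in the proof come from earlier work.
Monodromy groups are recognized from their invariant tensors of degree four,
as in Larsen's alternative \cite{Katz}.
A vector bundle on $C$ is recovered from the derivative of the period map,
as in \cite{CGGH} and \cite{LLS}.
The genus bound comes from a count of sections modelled on \cite{LL1}.
The arguments of \cite{LLS} also rely on polarized variations of Hodge structure
and on the semisimplicity of representations of $G$, and neither is available here.
Instead we reduce the crystalline Tate tensors modulo $p$ and differentiate them along
Schiffer variations of $C$.
This shows that they act on holomorphic forms on $Y\times Y$ through $G\wr\mathfrak S_2$,
with rational functions as coefficients (Proposition \ref{local}).
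The Cartier operator then forces the coefficients to lie in $\FF_p$
(Proposition \ref{constant}).

In Section \ref{S pre}, we introduce the families and bound the number of $\ell$-adic
invariants by the number of certain tensors in de Rham cohomology.
In Section \ref{S Schiffer}, we describe the Gauss--Manin connection along Schiffer variations,
and we derive from (A) or (B) the one geometric property that is needed.
In Section \ref{S mon}, we classify the tensors and compute the monodromy group.

\section{Preliminaries}\label{S pre}

\subsection{Families of curves with a group action}\label{SS fam}
We fix distinct primes $p$ and $\ell$, a finite group $G$ and an integer $h\ge2$.
Let $\cM_{h,G}$ be the stack over $\FF_p$ of smooth projective geometrically connected curves
of genus $h$ with a fiberwise faithful action of $G$.
It is finite and unramified over $\cM_h$, since automorphism schemes of such curves are
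finite and unramified \cite{DM}.

\begin{Def}
A \textit{general family of $G$-curves} is an object $\cY\to S$ of $\cM_{h,G}$ such that
$S$ is a smooth geometrically connected variety over a finite field $\FF_q$ and
the morphism $S\to(\cM_{h,G})_{\mathrm{red}}$ is \'etale.
\end{Def}

Every irreducible component of $\cM_{h,G}$ is dominated by a general family.
A general family remains general after pull-back to a connected variety \'etale over $S$,
if we enlarge $\FF_q$ accordingly.
We fix a general family.
Let $K$ be a separable closure of $\FF_q(S)$. We put $Y=\cY_K$,
and we denote by $\pi\colon Y\to C=Y/G$ the quotient and by $g$ the genus of $C$.
The $K$-points are dense in any smooth variety over $K$.

We put $H_\ell=H^1(Y,\Ql)$ and write
$H_\ell=\bigoplus_\rho\rho\otimes W_\rho$,
where $\rho$ runs over the irreducible representations of $G$ over $\Ql$.
The Grothendieck--Ogg--Shafarevich formula gives
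\begin{equation}\label{GOS}
\dim W_\rho\ge(2g-2)\dim\rho .
\end{equation}
The centralizer of $G$ in $\mathrm{Sp}(H_\ell)$ is
\begin{equation*}
\bZ=\prod_{\rho\text{ orthogonal}}\mathrm{Sp}(W_\rho)\times
\prod_{\rho\text{ symplectic}}\mathrm{O}(W_\rho)\times
\prod_{\{\rho,\rho^\vee\},\ \rho\not\cong\rho^\vee}\mathrm{GL}(W_\rho).
\end{equation*}
After a half Tate twist, $\pi_1(S)$ acts on $H_\ell$ through $\bZ$.
Let $\bM$ and $\bM_{\mathrm{geo}}$ be the Zariski closures of the images of
$\pi_1(S)$ and $\pi_1(S_{\overline\FF_q})$.
The group $\bM_{\mathrm{geo}}^\circ$ is semisimple \cite{De}.
The quotient $\bM/\bM_{\mathrm{geo}}$ is the Zariski closure of a cyclic group.
A power of its generator is semisimple, since the Frobenius endomorphism of
an abelian variety is semisimple. Hence $\bM^\circ$ is reductive.

\subsection{De Rham cohomology and the Cartier operator}\label{SS dR}
We put
\[
H=H^1_{\mathrm{dR}}(Y/K)\supset F=H^0(Y,\Omega_Y),
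\]
where $\Omega_Y=\Omega^1_{Y/K}$.
The cup product $\langle\ ,\ \rangle$ on $H$ is perfect and alternating, and $F$ is Lagrangian.
Each derivation $\xi$ of $K$ acts on $H$ by the Gauss--Manin connection $\nabla_\xi$.
The cup product and the action of $G$ are horizontal.
Restriction to the generic point of $Y$ is a map
\[
\res\colon H\longrightarrow\Omega^1_{K(Y)/K}/dK(Y).
\]
A prime denotes base change by the Frobenius of $K$.
Thus $Y'$ is the Frobenius twist of $Y$, and $F'=H^0(Y',\Omega_{Y'})$.
Let $\sC$ be the relative Cartier operator. Then
\[
\sV=\sC\circ\res\colon H\longrightarrow F'
\]
is surjective and its kernel is Lagrangian.

We recall the crystalline interpretation (see \cite{Oda} and \cite{BBM}).
Shrinking $S$ does not change $\bM$, so we assume that $S$ is affine.
Let $R$ be a $p$-adically complete formally smooth lift of $\cO(S)$ to $W(\FF_q)$,
with a lift $\phi$ of the Frobenius.
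The first crystalline cohomology of $\cY/S$ is a finite projective $R$-module $\bH$
with $\bH\otimes_RK=H$. It carries a connection, a perfect pairing, and
a $\phi$-linear map $\Phi$ with
$\langle\Phi\alpha,\Phi\beta\rangle=p\,\phi\langle\alpha,\beta\rangle$.
Modulo $p$, the map $\Phi$ kills the Hodge subbundle.
The map $p\Phi^{-1}\colon\bH\to\phi^*\bH$ is integral, and it induces $\sV$ on $H$.

\begin{Def}\label{adm}
A $K$-quadrilinear form $t\colon H^4\to K$ is \textit{admissible} if
\begin{itemize}
\item[(1)] $t$ is horizontal for the Gauss--Manin connection,
\item[(2)] $t$ vanishes whenever three of its arguments lie in $F$, and
\item[(3)] after any permutation of the four arguments, the endomorphism $T$ of $H^{\otimes2}$
defined by
$\langle T(\alpha_1\otimes\alpha_2),\alpha_3\otimes\alpha_4\rangle
=t(\alpha_1,\alpha_2,\alpha_3,\alpha_4)$
satisfies $\sV^{\otimes2}\circ T=T'\circ\sV^{\otimes2}$.
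\end{itemize}
\end{Def}

By (2), the endomorphism $T$ preserves $F^{\otimes2}$.
The admissible forms make up an $\FF_p$-vector space, which we denote by $\mathrm{Adm}$.

\subsection{Comparison with $\ell$-adic invariants}
The comparison of $\ell$-adic and $p$-adic invariants in the next proof is a standard use
of $L$-functions; see for example \cite{DA}.

\begin{Prop}\label{comparison}
The space of $\bM$-invariant quadrilinear forms on $H_\ell$ has dimension at most
$\dim_{\FF_p}\mathrm{Adm}$.
\end{Prop}

\begin{proof}
Let $\Lambda$ be the $\mathbb Z_p$-module of horizontal $R$-quadrilinear forms $t$ on $\bH$ with
\begin{equation}\label{Tate}
t(\Phi\alpha_1,\ldots,\Phi\alpha_4)=p^2\phi\bigl(t(\alpha_1,\ldots,\alpha_4)\bigr).
\end{equation}
If three of the $\alpha_i$ reduce into the Hodge subbundle, the left side is divisible by $p^3$.
Since $S$ is reduced, $t(\alpha_1,\ldots,\alpha_4)$ is then divisible by $p$.
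By \eqref{Tate}, each endomorphism $T$ of $\bH^{\otimes2}$ attached to $t$ commutes with
$\Phi^{\otimes2}$, and hence with $(p\Phi^{-1})^{\otimes2}$.
So the reduction of $t$ is admissible.
If this reduction is zero, then $t/p\in\Lambda$.
Thus $\Lambda/p\Lambda$ embeds in $\mathrm{Adm}$.
As $\Lambda$ is $p$-adically separated, its rank is at most $\dim_{\FF_p}\mathrm{Adm}$.

The $F$-isocrystal $\bH[1/p]$ comes from an abelian scheme, so it is overconvergent \cite{Et}.
Let $\mathcal A_p$ be the overconvergent $F$-isocrystal $\bH[1/p]^{\otimes4}(2)$,
and let $\mathcal A_\ell$ be the lisse sheaf with fiber $H_\ell^{\otimes4}$.
They are pure of weight zero and have the same $L$-function \cite{KM}.
In both theories this function is the alternating product of the characteristic polynomials
of Frobenius on the groups $H^i_c$, the group $H^i_c$ has weights at most $i$,
and Poincar\'e duality holds
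(see \cite{De} for $\mathcal A_\ell$, and \cite{ELS}, \cite{Ke1}, \cite{Ke2} for $\mathcal A_p$).
Therefore the order of its pole at $q^{-\dim S}$ equals, in both theories,
the multiplicity of the eigenvalue $1$ of the $q$-Frobenius on the space of geometric
global sections of the dual.
The $q$-Frobenius is semisimple on this space, because the space embeds in the fiber
at a closed point, where a power of the $q$-Frobenius is semisimple.
So the two fixed spaces have the same dimension.

The $\ell$-adic fixed space consists of the $\bM$-invariant quadrilinear forms.
By Galois descent, the $p$-adic fixed space has a basis over $W(\FF_q)[1/p]$
which is fixed by the semilinear Frobenius.
After multiplication by a power of $p$, this basis lies in $\Lambda$.
\end{proof}

\section{Schiffer variations}\label{S Schiffer}

This section concerns the deformations of $Y$ which reglue a neighborhood of one unramified
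fiber of $\pi$. They leave the cover unchanged near its branch points.
In Section \ref{SS GM}, we show that they are tangent to $S$, and we compute
the Gauss--Manin connection along them.
In Section \ref{SS three}, we show that holomorphic forms take independent values
on three general fibers.

\subsection{The Gauss--Manin connection along a Schiffer variation}\label{SS GM}
Let $y\in C(K)$ be a point over which $\pi$ is \'etale, and let $z$ be a local parameter at $y$.
We take an affine neighborhood of $y$ over which $\pi$ is \'etale, and on which
$z$ is \'etale and vanishes only at $y$.
Let $U_1$ be its preimage in $Y$. We put
\[
U_0=Y\setminus\pi^{-1}(y),\qquad
F_y=\{\omega\in F\mid\omega\text{ vanishes on }\pi^{-1}(y)\}.
\]

\begin{Lem}\label{Schiffer}
There is a derivation $D_y$ of $K(Y)$ which preserves $K$ and commutes with $G$, such that
$D_y$ preserves $\cO(U_0)$ and $D_y-z^{-1}\partial_z$ preserves $\cO(U_1)$.
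\end{Lem}

\begin{proof}
The map $z\colon U_0\cap U_1\to\mathbb G_m$ is \'etale.
So for each $N$, the substitution $z\mapsto z+\epsilon/z$ lifts uniquely to an automorphism
of $(U_0\cap U_1)\otimes K[\epsilon]/(\epsilon^N)$ which is the identity modulo $\epsilon$.
By uniqueness it commutes with $G$.
We glue the trivial deformations of $U_0$ and $U_1$ by these automorphisms.
By Grothendieck's existence theorem we obtain a morphism $\Spec K[[\epsilon]]\to\cM_{h,G}$.
It factors through the reduced substack.
It then lifts to $S$, extending the given $K$-point, as $S$ is \'etale over that substack.

Its first order part is a derivation $\FF_q(S)\to K$, which extends uniquely to
a derivation $\xi$ of $K$.
After changing the sign of $\xi$ if necessary, its Kodaira--Spencer class is
represented by the cocycle $z^{-1}\partial_z$.
This means that $\xi$ has lifts $D_0$ to $\cO(U_0)$ and $D_1$ to $\cO(U_1)$ with
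$D_0-D_1=z^{-1}\partial_z$.
The pair $(D_0,D_1)$ is unique, since $Y$ has no nonzero vector field.
Hence it is $G$-invariant, and we take $D_y=D_0$.
\end{proof}

We write $\nabla_y$ for the Gauss--Manin derivative along $D_y|_K$.
We write $L_y$ for the Lie derivative along $D_y$ on $\Omega^1_{K(Y)/K}$, so that
$L_y(f_1\,df_2)=D_y(f_1)\,df_2+f_1\,d(D_yf_2)$.

\begin{Lem}\label{GM}
The operator $\nabla_y$ has the following properties.
\begin{itemize}
\item[(1)] For $\omega,\eta\in F$ we have, with a universal sign,
\[
\langle\nabla_y\omega,\eta\rangle
=\pm\sum_{\pi(P)=y}\frac{\omega}{dz}(P)\,\frac{\eta}{dz}(P).
\]
\item[(2)] If $\omega\in F_y$, then $L_y\omega\in F$ and $\nabla_y\omega=L_y\omega$.
\item[(3)] We have $\res\circ\nabla_y=L_y\circ\res$.
\end{itemize}
\end{Lem}

\begin{proof}
We represent a class in $H$ by a triple $(\omega_0,\omega_1,f)$ with
$\omega_i\in\Omega_Y(U_i)$ and $\omega_0-\omega_1=df$.
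Put $v=z^{-1}\partial_z$.
By the \v Cech description of the Gauss--Manin connection \cite{KO},
$\nabla_y$ acts on the first component by $L_y$, which gives (3).
For $\omega\in F$ the same description reads
\[
\nabla_y\omega=(L_{D_0}\omega,\ L_{D_1}\omega,\ \iota_v\omega).
\]
The image of this class in $H^1(Y,\cO_Y)$ is the class of $\iota_v\omega$.
Its pairing with $\eta$ is a sum of residues, which gives (1).
If $\omega\in F_y$, then $\iota_v\omega$ is regular on $U_1$.
The triple is then cohomologous to $(L_y\omega,L_y\omega,0)$, which gives (2).
\end{proof}

\subsection{Values of holomorphic forms on three fibers}\label{SS three}

\begin{Def}
We say that $Y$ \textit{separates three fibers} if $h^0(Y,\cO_Y(\pi^*D))=1$
for a general effective divisor $D$ of degree three on $C$.
\end{Def}

By Serre duality this means that $F\to H^0(\Omega_Y|_{\pi^*D})$ is surjective.
It implies $g\ge3$.

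\begin{Prop}\label{three}
If $\pi$ satisfies condition \textup{(A)} or condition \textup{(B)} of the introduction,
then $Y$ separates three fibers.
\end{Prop}

\begin{proof}
We work over an algebraic closure $k$ of $K$, and we assume that the conclusion fails.

First we treat (B).
Let $D$ be general of degree three, and let $f\in H^0(\cO_Y(\pi^*D))$ be nonconstant.
As $g\ge3$, we have $f\notin k(C)$.
So $f$ generates an intermediate cover $Y_1\to C$ of some degree $d\ge2$.
The discriminant of the minimal polynomial of $f$ is a nonzero section of $\cO_C(d(d-1)D)$.
Its divisor contains the discriminant of $Y_1\to C$. This contradicts (B).

Next we treat (A).
Let $n\le3$ be the least degree for which $h^0(\cO_Y(\pi^*D))>1$ holds for general,
and hence for all, effective $D$.
We fix a general effective divisor $D_0$ of degree $n-1$.
For a point $x\notin D_0$ which is not a branch point, the $G$-module
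\[
Q_x=H^0(\cO_Y(\pi^*(D_0+x)))/k
\]
is nonzero, and it embeds in the space of polar parts along $\pi^{-1}(x)$.
There is a simple $k[G]$-module $V$ with $(Q_x\otimes V)^G\ne0$ for infinitely many $x$.
We put
\[
r=\dim V,\qquad e=\dim H^1(G,V),\qquad\cE=(\pi_*\cO_Y\otimes V)^G .
\]
The bundle $\cE$ has rank $r$.
Since $\pi^*\cE$ embeds in $\cO_Y\otimes V$, every subsheaf of $\cE$ has degree at most zero.

Let $N$ be the kernel of $H^1(C,\cE)\to H^1(Y,\cO_Y)\otimes V$. Then $\dim N\le e$.
Indeed, on a covering of $C$ by two affine sets, a class in $N$ is represented by an invariant
section $f_0-f_1$, where $f_0,f_1$ are sections of $\cO_Y\otimes V$ over the two preimages.
The map $\gamma\mapsto\gamma f_0-f_0=\gamma f_1-f_1$ is a cocycle of $G$ with values in $V$.
It is a coboundary only if the class is zero.

Put $\cF=\cE^\vee\otimes\Omega_C(-D_0)$.
Let $\Gamma\subset H^0(\cF)$ be the subspace orthogonal to $N$ under Serre duality.
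It has codimension at most $e$.
A nonzero element of $(Q_x\otimes V)^G$ is a polar part of $\cE$ along $D_0+x$
which is nonzero at $x$ and whose class lies in $N$.
So $\Gamma$ does not generate the fiber of $\cF$ at $x$, for infinitely many $x$.
Hence $\Gamma\subset H^0(\cU)$ for a subbundle $\cU\subset\cF$ of corank one.

Let $\cL\subset\cE(D_0)$ be the line subbundle which annihilates $\cU$, and put $m=-\deg\cL$.
Then $\cF/\cU=\cL^{-1}\otimes\Omega_C$ and $h^1(\cU)=h^0(\cE(D_0)/\cL)$. Thus
\begin{equation}\label{count}
e\ge h^0(\cF)-h^0(\cU)\ge\chi(\cF/\cU)-h^1(\cU)=g-1+m-h^0(\cE(D_0)/\cL).
\end{equation}
Let $\mathcal B\subset\cE(D_0)/\cL$ be the subsheaf generated by the global sections,
and let $s\le r-1$ be its rank.
Its preimage in $\cE(D_0)$ has rank $s+1$, and so has degree at most $2(s+1)$.
Since $\mathcal B$ contains $\cO_C^{\oplus s}$ with a quotient of length $\deg\mathcal B$, we get
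\[
h^0(\cE(D_0)/\cL)\le s+\deg\mathcal B\le3s+2+m\le3r-1+m .
\]
Now \eqref{count} gives $g\le3r+e$.
Every simple $k[G]$-module is defined over $\Fbar$, so this contradicts (A).
\end{proof}

\begin{Rem}\label{limit}
The term $\dim H^1(G,V)$ cannot be omitted from Proposition \ref{three}.
Let $C$ be ordinary, and let $Y$ be its maximal elementary abelian \'etale $p$-cover.
Then $G=(\mathbb Z/p)^g$ has only the trivial simple module.
The map $H^1(C,\cO_C)\to H^1(Y,\cO_Y)$ is zero, so $h^0(\cO_Y(\pi^*x))\ge2$ for every $x$.
Our method says nothing about the monodromy of this cover.
\end{Rem}

\section{Monodromy groups}\label{S mon}

Throughout this section we assume that $Y$ separates three fibers.
In Section \ref{SS local}, we describe the endomorphisms of $H$ and $H^{\otimes2}$ which
respect holomorphic forms together with all their Schiffer derivatives.
In Section \ref{SS Cartier}, we bring in the Cartier operator.
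In Section \ref{SS tensors}, we classify the admissible forms.
The main theorem is deduced in Section \ref{SS main}.

\subsection{Endomorphisms preserving holomorphic forms}\label{SS local}
We call $y\in C(K)$ \textit{good} if it is not a branch point and
$F\to H^0(\Omega_Y|_{\pi^*(x_1+x_2+y)})$ is surjective for general $x_1,x_2$.
All but finitely many points are good.
Below, $\nabla_y$ is used only for good points.

Let $n\in\{1,2\}$. We put $N_n=K(Y^n)$ and $G_n=G\wr\mathfrak S_n$.
We regard $F^{\otimes n}$ as the space of holomorphic $n$-forms on $Y^n$.
The group $G_n$ acts on rational $n$-forms. We multiply the natural action by the sign character,
so that the transposition acts on $F^{\otimes2}$ by exchanging the factors.
The derivation $D_y$ extends to $N_n$ by the Leibniz rule.
Its Lie derivative $L_y$ on rational forms commutes with $G_n$ and with $d$.

\begin{Lem}\label{basic}
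Let $y$ be good.
\begin{itemize}
\item[(1)] We have $F_y^{\otimes n}=\{u\in F^{\otimes n}\mid\nabla_yu\in F^{\otimes n}\}$.
\item[(2)] If $b_w\in N_n$ and $\sum_{w\in G_n}b_w\,w(u)=0$ for all $u\in F_y^{\otimes n}$,
then all $b_w$ vanish.
\item[(3)] The space $(H/F)^{\otimes n}$ is spanned by the images of
$\nabla_{x_1}F\otimes\cdots\otimes\nabla_{x_n}F$, where $(x_1,\ldots,x_n)$ runs over
any Zariski dense set of $n$-tuples of good points.
\end{itemize}
\end{Lem}

\begin{proof}
The map $F\to H/F=F^\vee$ induced by $\nabla_y$ is $K$-linear.
By Lemma \ref{GM} (1), it has kernel $F_y$, and its image is the annihilator of $F_y$.
This gives (1).
It also gives (3), since an element of $F^{\otimes n}$ which annihilates all these images
vanishes on a dense subset of $Y^n$.
Finally, the forms in $F_y$ take arbitrary values on two general fibers of $\pi$.
So the forms in $F_y^{\otimes n}$ take arbitrary values on a general $G_n$-orbit in $Y^n$.
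Such an orbit is free, and (2) follows.
\end{proof}

\begin{Def}
We denote by $\cZ_n$ the largest $K$-subspace of $\End_K(H^{\otimes n})$ which is stable
under all the $\nabla_y$ and whose elements preserve $F^{\otimes n}$.
\end{Def}

\begin{Prop}\label{local}
For $T\in\cZ_n$ there are unique functions $a_w(T)\in N_n$ such that
\begin{equation}\label{symbol}
Tu=\sum_{w\in G_n}a_w(T)\,w(u)\qquad\text{for all }u\in F^{\otimes n}.
\end{equation}
They satisfy $a_w(\nabla_yT)=D_y(a_w(T))$, and $d\,a_w(T)=0$ in $\Omega^1_{N_n/K}$.
\end{Prop}

\begin{proof}
For $u\in F_y^{\otimes n}$, the element $\nabla_y(Tu)=(\nabla_yT)u+T(\nabla_yu)$
lies in $F^{\otimes n}$.
By Lemma \ref{basic} (1), $T$ preserves $F_y^{\otimes n}$ for every good $y$.

Let $P$ be a general $K$-point of $Y^n$, lying over $(x_1,\ldots,x_n)$.
We claim that the forms in $F^{\otimes n}$ which vanish on the orbit $G_nP$ make up
the subspace $\sum_iF_{x_i}^{\otimes n}$.
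For $n=1$ this is the definition of $F_{x_1}$.
For $n=2$, put $F_0=F_{x_1}\cap F_{x_2}$, and write $F=E_1\oplus E_2\oplus F_0$ with
$F_{x_1}=E_2\oplus F_0$ and $F_{x_2}=E_1\oplus F_0$.
Evaluation on $G_nP$ is injective on $(E_1\otimes E_2)\oplus(E_2\otimes E_1)$.
It kills the other seven summands of $F^{\otimes2}$, whose sum is
$F_{x_1}^{\otimes2}+F_{x_2}^{\otimes2}$. This proves the claim.

Hence $(Tu)(P)=0$ whenever $w(u)(P)=0$ for all $w$.
As such points $P$ are dense, the $N_n$-linear map on $F^{\otimes n}\otimes_KN_n$ given by
$u\mapsto Tu$ factors through $u\mapsto(w(u))_w$. This is \eqref{symbol}.
Uniqueness follows from Lemma \ref{basic} (2).

Let $u\in F_y^{\otimes n}$.
By Lemma \ref{GM} (2), $\nabla_y$ agrees with $L_y$ on both $u$ and $Tu$. Therefore
\[
(\nabla_yT)u=L_y(Tu)-T(L_yu)=\sum_wD_y(a_w(T))\,w(u).
\]
By Lemma \ref{basic} (2), we get $a_w(\nabla_yT)=D_y(a_w(T))$.

The space $\cZ_n$ has finite dimension, and $a_w$ is $K$-linear.
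So one divisor $B\subset Y^n$ contains the poles of all the functions $a_w(T)$.
Let $P\in Y(K)$ lie over a good point $y$, with $\{P\}\times Y^{n-1}\not\subset B$.
Let $\cO$ be the local ring of $Y^n$ at the generic point of $\{P\}\times Y^{n-1}$.
By Lemma \ref{Schiffer}, $D_y$ is the sum of a derivation preserving $\cO$ and
of $z^{-1}\partial_z$ acting in the first variable.
Both $a_w(T)$ and $D_y(a_w(T))$ lie in $\cO$.
So $\partial_za_w(T)$ vanishes along $\{P\}\times Y^{n-1}$.
This holds for infinitely many $P$, so the differential of $a_w(T)$ in the first variable is zero.
For $n=2$ the same argument applies to the second variable.
\end{proof}

\subsection{Compatibility with the Cartier operator}\label{SS Cartier}
By the relative Frobenius we identify $N_n'=K((Y')^n)$ with the kernel of $d$ in $N_n$.
Under this identification, the base change of $a\in N_n$ is $a^p$.
The Cartier operator $\sC_n\colon\Omega^n_{N_n/K}\to\Omega^n_{N_n'/K}$ is $N_n'$-linear,
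commutes with $G_n$, and kills exact forms.
The exterior product of the maps $\res$ is a map
\[
\res_n\colon H^{\otimes n}\longrightarrow\Omega^n_{N_n/K}/d\Omega^{n-1}_{N_n/K}.
\]
It satisfies $\sC_n\circ\res_n=\sV^{\otimes n}$ and $\res_n\circ\nabla_y=L_y\circ\res_n$.

For $T\in\cZ_n$ we put $\tau_T=\sum_wa_w(T)\,w$.
By Proposition \ref{local}, its coefficients lie in $N_n'$.
So $\tau_T$ acts on the target of $\res_n$ and on $\Omega^n_{N_n'/K}$,
and it commutes with $\sC_n$.
Note that Lemma \ref{basic} (2) also holds for $Y'$, by base change.

\begin{Lem}\label{surj}
Put
\[
\cH_n=\{u\in H^{\otimes n}\mid\res_n(Tu)=\tau_T\res_n(u)\text{ for all }T\in\cZ_n\}.
\]
Then $\cH_1=H$ and $\sV^{\otimes2}(\cH_2)=(F')^{\otimes2}$.
\end{Lem}

\begin{proof}
The $K$-subspace $\cH_n$ contains $F^{\otimes n}$. It is stable under $\nabla_y$.
Indeed, $[L_y,\tau_T]=\tau_{\nabla_yT}$ by Proposition \ref{local}, so for $u\in\cH_n$ we have
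\[
\res_n(T\nabla_yu)=L_y\tau_T\res_n(u)-\tau_{\nabla_yT}\res_n(u)=\tau_T\res_n(\nabla_yu).
\]
By Lemma \ref{basic} (3), we get $\cH_1=H$.

Let $b$ be a bilinear form on $F'$ which annihilates $\sV^{\otimes2}(\cH_2)$.
We define $T\in\End_K(H)$ by $\langle T\alpha,\beta\rangle=b(\sV\alpha,\sV\beta)$.
We identify bilinear forms on $H$ with endomorphisms in this way.
Then the annihilator of $\cH_2$ is stable under the $\nabla_y$,
and its elements preserve $F$, because $F$ is Lagrangian.
Hence $T\in\cZ_1$.

The image of $T$ is orthogonal to the Lagrangian subspace $\ker\sV$, so $\sV\circ T=0$.
Since $\cH_1=H$, we have $\tau_T\circ\sV=\sV\circ T=0$.
Thus $\tau_T$ kills $F'$, and all its coefficients vanish.
By Proposition \ref{local}, both $T$ and $\nabla_yT$ then kill $F$.
So $T$ kills $F$ and all the $\nabla_yF$, that is, $T=0$.
As $\sV$ is surjective, $b=0$.
\end{proof}

\begin{Prop}\label{constant}
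Let $T$ be a horizontal endomorphism of $H^{\otimes2}$ which preserves $F^{\otimes2}$
and satisfies $\sV^{\otimes2}\circ T=T'\circ\sV^{\otimes2}$.
Then $T$ acts on $F^{\otimes2}$ as an element of $\FF_p[G_2]$.
\end{Prop}

\begin{proof}
The line $KT$ is stable under the $\nabla_y$, so $T\in\cZ_2$. Put $a_w=a_w(T)$.
The base change of \eqref{symbol} shows that $T'$ acts on $(F')^{\otimes2}$ as $\sum_wa_w^p\,w$.
For $u\in\cH_2$ we have
\[
\sum_wa_w^p\,w(\sV^{\otimes2}u)=\sV^{\otimes2}(Tu)
=\sC_2\bigl(\tau_T\res_2(u)\bigr)=\sum_wa_w\,w(\sV^{\otimes2}u).
\]
By Lemma \ref{surj}, the operator $\sum_w(a_w^p-a_w)w$ kills $(F')^{\otimes2}$.
Hence $a_w^p=a_w$ for all $w$.
\end{proof}

\subsection{Classification of the admissible forms}\label{SS tensors}
Let $m=ij|kl$ be one of the three partitions of $\{1,2,3,4\}$ into two pairs.
We denote by $\Sigma_m$ the $\FF_p$-span of the forms
\begin{equation}\label{standard}
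(\alpha_1,\ldots,\alpha_4)\longmapsto
\langle\gamma\alpha_i,\alpha_j\rangle\,\langle\delta\alpha_k,\alpha_l\rangle,
\qquad\gamma,\delta\in G .
\end{equation}
These forms are horizontal. The space $\Sigma_m$ depends only on the partition,
since $\langle\gamma\alpha,\beta\rangle=-\langle\gamma^{-1}\beta,\alpha\rangle$.

\begin{Lem}\label{vanish}
A horizontal quadrilinear form $t$ on $H$ which vanishes whenever two of its arguments
lie in $F$ is zero.
\end{Lem}

\begin{proof}
Let $\omega_1,\omega_2,\omega_3\in F$ and $\alpha,\beta\in H$, and let $x,y$ be good.
If $\omega_1\in F_x$, we differentiate $t(\omega_1,\omega_2,\beta,\alpha)=0$ and obtain
$t(\omega_1,\nabla_x\omega_2,\beta,\alpha)=0$.
In the same way $t(\omega_1,\beta,\nabla_y\omega_3,\alpha)=0$ if $\omega_1\in F_y$.
For general $(x,y)$ we have $F_x+F_y=F$. Hence
\[
t(\omega_1,\nabla_x\omega_2,\nabla_y\omega_3,\alpha)=0\qquad\text{for all }\omega_1\in F .
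\]
By Lemma \ref{basic} (3) with $n=2$, the form $t$ vanishes whenever its first argument lies in $F$.
Differentiating once more, it vanishes whenever its first argument lies in some $\nabla_yF$.
So $t=0$ by Lemma \ref{basic} (3) with $n=1$.
\end{proof}

\begin{Prop}\label{tensors}
Every admissible form lies in $\Sigma_{12|34}+\Sigma_{13|24}+\Sigma_{14|23}$.
In particular $\dim_{\FF_p}\mathrm{Adm}\le3|G|^2$.
\end{Prop}

\begin{proof}
Let $t$ be admissible.
For a pair $I\subset\{1,2,3,4\}$, we write $t|_I$ for the restriction of $t$ to the
quadruples with $\alpha_i\in F$ for $i\in I$.
The forms in $\Sigma_{I|I^c}$ restrict to zero.
By Proposition \ref{constant}, we can choose $s_{I,m}\in\Sigma_m$, for the two partitions
$m\ne I|I^c$, such that
\begin{equation}\label{restr}
t|_I=\sum_{m\ne I|I^c}s_{I,m}|_I .
\end{equation}

We claim that $s_{I,m}$ does not depend on $I$.
The four pairs $I$ which occur for a given $m$ are connected to each other by exchanging
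the two members of a block of $m$.
By symmetry, it is enough to treat $m=14|23$ and the pairs $\{1,2\}$ and $\{1,3\}$.
Let $y$ be good, and take $\omega_1\in F_y$, $\omega_2,\omega_3\in F$ and $\alpha\in H$.
We differentiate the identity $t(\omega_1,\omega_2,\omega_3,\alpha)=0$.
Since $\nabla_y\omega_1\in F$, Definition \ref{adm} (2) leaves only two terms:
\begin{equation}\label{two terms}
t(\omega_1,\nabla_y\omega_2,\omega_3,\alpha)+t(\omega_1,\omega_2,\nabla_y\omega_3,\alpha)=0 .
\end{equation}
We evaluate them by \eqref{restr}, with $I=\{1,3\}$ and $I=\{1,2\}$ respectively.
By Lemma \ref{GM} (1), $\gamma\omega_1$ is orthogonal to $\nabla_yF$ for every $\gamma\in G$.
So only the partition $14|23$ contributes.
Since $F$ is isotropic, we have
$\langle\delta\omega_2,\nabla_y\omega_3\rangle=-\langle\delta\nabla_y\omega_2,\omega_3\rangle$.
We write
\[
s_{\{1,3\},m}-s_{\{1,2\},m}
=\sum_{\gamma,\delta}c_{\gamma,\delta}\,
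\langle\gamma\alpha_1,\alpha_4\rangle\langle\delta\alpha_2,\alpha_3\rangle .
\]
Then \eqref{two terms} becomes
\[
\sum_{\gamma,\delta}c_{\gamma,\delta}\,
\langle\gamma\omega_1,\alpha\rangle\,\langle\nabla_y(\delta\omega_2),\omega_3\rangle=0 .
\]
The bilinear forms $\langle\gamma\omega_1,\alpha\rangle$ on $F_y\times H$ are linearly independent
by Lemma \ref{basic} (2).
The bilinear forms $\langle\nabla_y(\delta\omega_2),\omega_3\rangle$ on $F\times F$ are
linearly independent by Lemma \ref{GM} (1), because $G$ acts freely on $\pi^{-1}(y)$
and the forms in $F$ take arbitrary values there.
So all $c_{\gamma,\delta}$ vanish, and the claim follows.

We denote the common value of the $s_{I,m}$ by $s_m$.
The form $t-\sum_ms_m$ is horizontal, and by \eqref{restr} it vanishes whenever
two arguments lie in $F$. By Lemma \ref{vanish} it is zero.
\end{proof}

\subsection{Computation of the monodromy groups}\label{SS main}

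\begin{Thm}\label{main}
Let $G$ be a finite group, and let $\cY\to S$ be a general family of $G$-curves
in characteristic $p$. Assume that $Y$ separates three fibers;
this is the case if $\pi\colon Y\to C$ satisfies \textup{(A)} or \textup{(B)}.
Then for every prime $\ell\ne p$ we have
\[
\bM_{\mathrm{geo}}^\circ=
\prod_{\rho\text{ \rm orthogonal}}\mathrm{Sp}(W_\rho)\times
\prod_{\rho\text{ \rm symplectic}}\mathrm{SO}(W_\rho)\times
\prod_{\{\rho,\rho^\vee\},\ \rho\not\cong\rho^\vee}\mathrm{SL}(W_\rho).
\]
\end{Thm}

\begin{proof}
The statement on (A) and (B) is Proposition \ref{three}.
After replacing $S$ by a finite \'etale cover, we may assume that $\bM$ is connected.
By Propositions \ref{comparison} and \ref{tensors}, the space of $\bM$-invariant
quadrilinear forms on $H_\ell$ has dimension at most $3|G|^2$.

The formulas \eqref{standard} define $3|G|^2$ forms on $H_\ell$ which are $\bZ$-invariant.
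We check that they are linearly independent.
Since $g\ge3$, we have $\dim W_\rho\ge4\dim\rho$ by \eqref{GOS}.
So $H_\ell$ contains the hyperbolic symplectic $G$-module on $\Ql[G]^{\oplus2}$.
In other words, there are vectors $e_1,e_2,f_1,f_2$ such that
$\langle\gamma e_i,e_j\rangle=\langle\gamma f_i,f_j\rangle=0$, and
$\langle\gamma e_i,f_j\rangle$ is $1$ for $(\gamma,i)=(1,j)$ and $0$ otherwise.
We put $(\gamma^{-1}e_1,f_1,\delta^{-1}e_2,f_2)$ in the positions $(i,j,k,l)$.
On this quadruple the form \eqref{standard} takes the value $1$, and all the others vanish.

It follows that $\bM$ and $\bZ$ have the same invariant quadrilinear forms.
As $H_\ell$ is self-dual, they have the same commutant on $\End(H_\ell)$.
Since $\bM$ is reductive, every $\bM$-submodule of $\End(H_\ell)$ is the image of
an element of this commutant. So every $\bM$-submodule is $\bZ$-stable.

In particular, the Lie algebra $\mathfrak m$ of $\bM$ is an ideal in the Lie algebra
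$\mathfrak z$ of $\bZ$.
Suppose that a simple ideal $\mathfrak s$ of $[\mathfrak z,\mathfrak z]$ is not contained
in $\mathfrak m$. Then $[\mathfrak m,\mathfrak s]=0$.
Every line in $\mathfrak s$ is thus an $\bM$-submodule, and hence an ideal of $\mathfrak s$,
which is absurd.
So $\mathfrak m$ contains $[\mathfrak z,\mathfrak z]$.
As $\bM/\bM_{\mathrm{geo}}$ is commutative, the Lie algebra of $\bM_{\mathrm{geo}}$ contains
$[\mathfrak m,\mathfrak m]=[\mathfrak z,\mathfrak z]$.
It is semisimple, so it is equal to $[\mathfrak z,\mathfrak z]$.
\end{proof}

\begin{Cor}\label{cor}
Let $Y$ be the geometric generic member of an irreducible component of $\cM_{h,G}$,
and assume that $Y\to Y/G$ satisfies \textup{(A)} or \textup{(B)}. Then:
\begin{itemize}
\item[(1)] no nonzero vector of $H^1(Y,\Ql)$ has a finite orbit under the geometric monodromy;
\item[(2)] the endomorphism algebra of the Jacobian of $Y$ is $\QQ[G]$;
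\item[(3)] the Jacobian of $Y$ has no nonzero isogeny factor defined over $\Fbar$,
and $Y$ has no nonconstant map to a curve of positive genus defined over $\Fbar$.
\end{itemize}
In particular, these statements hold for every connected \'etale $G$-cover of the
geometric generic curve of genus $g$ in characteristic $p$, when $g$ satisfies \textup{(A)}.
\end{Cor}

\begin{proof}
By \eqref{GOS} and Theorem \ref{main}, the spaces $W_\rho$ are nontrivial, irreducible and
pairwise nonisomorphic representations of $\bM_{\mathrm{geo}}^\circ$.
This gives (1).
It also shows that $\Ql[G]$ acts faithfully on $H_\ell$ and is the commutant of
$\bM_{\mathrm{geo}}^\circ$.
The endomorphisms of the Jacobian are defined over a finite extension of $\FF_q(S)$,
so they commute with $\bM_{\mathrm{geo}}^\circ$.
Hence the endomorphism algebra has dimension at most $|G|$ over $\QQ$, and (2) follows.
An isogeny factor or a map as in (3) would give a nonzero subspace of $H_\ell$ fixed by
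$\bM_{\mathrm{geo}}^\circ$, contrary to (1).
Finally, the curves with a free action form an open substack of $\cM_{h,G}$ which is
\'etale over $\cM_g$.
So a connected \'etale $G$-cover of the geometric generic curve is the geometric generic member
of an irreducible component.
\end{proof}

\end{document}
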